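\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hodge}{\mathbb{E}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ka}{\varkappa}
\newcommand{\bph}{\boldsymbol{\phi}}
\newcommand{\pt}{\mathsf{p}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\lan}{\langle}
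\newcommand{\ran}{\rangle}

\begin{document}

\title{Hodge integrals on $K3$ surfaces and spectral curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Katz-Klemm-Vafa formula evaluates $\lambda_g$ on the reduced
virtual class of maps to a $K3$ surface. We evaluate every polynomial
in the Hodge classes, in all genera and all primitive curve classes, by
one determinantal formula. The formula extends to every semisimple
cohomological field theory. For the theory of a compact spectral curve,
the answer is found by attaching a handle to the curve, and the Bergman
tau function takes the place of the discriminant modular form.

We prove that the proposed answer satisfies Pixton's relations. These
relations, a degeneration, and the $\lambda_g$ integrals are then shown
to leave no other possibility.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

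\section*{Introduction}

\subsection{The Katz-Klemm-Vafa formula}
Let $S$ be a projective $K3$ surface, and let $\beta$ be a primitive
effective class with $\lan\beta,\beta\ran=2h-2$. The space of stable
maps $\Mbar_{g,n}(S,\beta)$ has a reduced virtual class of dimension
$g+n$. For $n=0$, we may therefore integrate any polynomial of degree
$g$ in the Chern classes $\lambda_i$ of the Hodge bundle $\hodge$.

Throughout the paper, $\ka=\ii\,u$ and
$\Delta(q)=q\prod_{n\geq1}(1-q^n)^{24}$. Let
\begin{align*}
\Theta(v)&=(e^{v/2}-e^{-v/2})\prod_{n\geq 1}
\frac{(1-q^ne^v)(1-q^ne^{-v})}{(1-q^n)^2}\\
&=v\exp\Big(-2\sum_{k\geq1}G_{2k}(q)\frac{v^{2k}}{(2k)!}\Big).
\end{align*}
The $G_{2k}$ are the Eisenstein series. The main theorem of Maulik,
Pandharipande, and Thomas \cite{MPT} is the evaluation
\begin{equation}\label{kkv}
\sum_{g}u^{2g-2}\int_{[\Mbar_g(S,\beta)]^{\red}}(-1)^g\lambda_g
=[q^{h-1}]\ \frac{-1}{\Theta(\ka)^2\,\Delta(q)}
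\end{equation}
predicted by Katz, Klemm, and Vafa \cite{KKV}. Pandharipande and Thomas
\cite{PT} later treated $\lambda_g$ in imprimitive classes. Other Hodge
integrals can be computed one at a time from Mumford's formula
\cite{Mum} and the algorithm of \cite[Section 7]{MPT}. We will find a
formula for all of them.

In genus 0 and 1, every Hodge integral is contained in \eqref{kkv}. We
write $\equiv$ between two series whose coefficients of $u^{2g-2}$ agree
for all $g\geq2$.

\subsection{All Hodge integrals}\label{allhodge}
Let $J=\Theta'/\Theta$, taken here with modular parameter $Q$. For
variables $c$ and $s$, put
\begin{equation}\label{model}
x=c-\frac{s^2}{2}J'(v),\qquad \zeta=\sqrt{2x}=\frac sv+\cdots,\qquad
\chi_k=\frac{\zeta^{2k+1}}{(2k+1)!!}\,.
\end{equation}
Define a vector $A$ and matrices $C,P$, with indices $k,l\geq 0$, by
\begin{gather*}
A_k=-\Res_{v=0}\chi_k\,dv,\qquad
C_{kl}=-\Res_{v=0}\Res_{v'=0}\chi_k(v)\chi_l(v')J'(v-v')\,dv'dv,\\
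P_{k0}=0,\qquad P_{k,l+1}=-C_{k+1,l}\,.
\end{gather*}
The entries are polynomials in $c,s,G_2,G_4,G_6$. For example, $A_0=-s$
and $C_{00}=c+3s^2G_2$. For a vector $\phi=(\phi_0,\phi_1,\ldots)$, let
\begin{equation}\label{ff}
f_1=\ka+\sum_kA_k\phi_{k+1},\qquad f_2=\phi_0+\sum_kC_{0k}\phi_{k+1}\,.
\end{equation}

Given parameters $\epsilon_1,\epsilon_2,\ldots$, define $U$, $\phi^0$,
and $E$ by
\begin{gather}
U(z)=\exp\Big(-\sum_{k\geq1}\epsilon_k\frac{B_{2k}}{(2k)!}z^{2k-1}\Big),
\qquad \sum_k\phi^0_kz^k=-zU(z),\label{hodgedata}\\
\sum_{k,l}E_{kl}z^kw^l=\frac{1-U(z)U(w)^T}{z+w}\,.\label{edge}
\end{gather}
The $B_{2k}$ are the Bernoulli numbers, and the transpose is for later
use. Substitute $\phi=(1-EP)^{-1}\phi^0$ in \eqref{ff}. The equations
$f_1=f_2=0$ then have a unique solution $s=-\ka+O(u^3)$, $c=O(u^2)$. Let
$\mathsf{Jac}$ be the determinant $\partial(f_1,f_2)/\partial(c,s)$,
computed after the substitution.

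\begin{thm}\label{one}
For every primitive class $\beta$,
\begin{multline*}
\sum_g u^{2g-2}\int_{[\Mbar_g(S,\beta)]^{\red}}
\exp\Big(\sum_{k\geq1}\epsilon_k\ch_{2k-1}(\hodge)\Big)\\
\equiv\ [Q^{h-1}]\
\frac{\ka\,\exp\big(-(h-1)A^TE(1-CE)^{-1}A\big)}
{\Delta(Q)\,s^3\,\mathsf{Jac}\,\det(1-EC)^{11}\det(1-EP)}\,,
\end{multline*}
where the right side is evaluated at the solution of $f_1=f_2=0$.
\end{thm}

The odd Chern characters generate the ring of Hodge classes, so Theorem
\ref{one} covers every Hodge integral. Only a finite corner of each
matrix contributes in a given genus. For instance, the coefficients of
$\epsilon_1^2u^2$ are those of $(2G_2^2+G_4/6)/\Delta$, as required by
$\lambda_1^2=2\lambda_2$ and \eqref{kkv}.

\subsection{Cohomological field theories}\label{cohft}
The integrand of Theorem \ref{one} is a sum over graphs of the following
kind. Fix $m$ colors, a vector $\phi^0=(\phi^0_{jk})_{1\leq j\leq m,\,
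k\geq0}$ with
$$\phi^0_{j0}=0,\qquad b_j=-\phi^0_{j1}\neq0,$$
and an $m\times m$ matrix $U(z)=1+O(z)$ with $U(z)U(-z)^T=1$. Define $E$
by \eqref{edge}, and let $T_j(z)=\sum_{k\geq2}\phi^0_{jk}z^k$. For
$t_1,\ldots,t_n\in\C^m[[z]]$, the {\em graph sum}
$\Omega_{g,n}(t_1,\ldots,t_n)$ on $\Mbar_{g,n}$ runs over stable graphs
with colored vertices, weighted by $1/|\mathrm{Aut}|$. Legs carry
$t_a(\psi)$, edges carry $E(\psi,\psi')$, and a vertex of color $j$,
genus $g'$, and valence $n'$ carries
$$\sum_{N\geq0}\frac{b_j^{2-2g'-n'-N}}{N!}\,
\pi_{N*}\big(T_j(\psi_{n'+1})\cdots T_j(\psi_{n'+N})\big).$$
Here $\pi_N$ forgets the last $N$ markings.

By Mumford's formula, the data \eqref{hodgedata} give the integrand of
Theorem \ref{one}. By the Givental-Teleman classification
\cite{Giv,Tel}, every semisimple cohomological field theory with unit is
a graph sum. Theorem \ref{general} in Section \ref{gauss} extends
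Theorem \ref{one} to all graph sums, with arbitrary insertions from
$H^*(S)$.

\subsection{Spectral curves}\label{spec}
Let $\Sigma$ be a compact Riemann surface with a symplectic homology
basis. Let $\sB$ be the canonical bidifferential with vanishing
$a$-periods. Let $dx$ and $dy$ be meromorphic differentials. We assume
the zeros $r_1,\ldots,r_m$ of $dx$ are simple, and that $dy$ is regular
and nonzero there. Near $r_j$, write $x=e_j+\zeta_j^2/2$ and
$y'=dy/d\zeta_j$.

For a differential $\alpha$ near $r_j$, let $\phi_{jk}(\alpha)$ be
$(2k-1)!!$ times the coefficient of $\zeta_j^{2k}d\zeta_j$. Put
$$\omega=y\,dx,\quad \phi^0=\phi(\omega),\quad
\xi_{jk}(p)=\phi_{jk}\big(\sB(\cdot,p)\big),\quad
E_{jk,ln}=\phi_{jk}(\xi_{ln}).$$
Then $E$ has the form \eqref{edge}, with $U$ given by the Laplace
transforms of the forms $\xi_{j0}$, see \cite[Appendix B]{Ey}. The
resulting graph sums are those of topological recursion \cite{DOSS,Ey}.
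Up to signs, they include the shifted $r$-spin classes \cite{DNOPS} and
the equivariant theories of toric Calabi-Yau 3-folds $Y$ \cite{FLZ}. In
the latter case we are counting curves in $S\times Y$, a Calabi-Yau
5-fold of the kind studied in \cite{BS}.

Fix $i$. Choose small discs around the $r_j$, each a double cover of a
disc in the $x$-line. Replace the $i^{th}$ by a double cover with three
branch points, and let the branch points of the others move. We obtain a
curve $\Sigma^+$ with one more handle, with new cycles $a_0,b_0$, on
which $x$ is still defined. We ask for $\omega^+=y^+dx$ satisfying:
\begin{enumerate}
\item[(i)] outside the discs, $\omega^+-\omega$ is holomorphic with
vanishing $a$-periods,
\item[(ii)] on the new pieces, $y^+$ is holomorphic, with periods $0$
along $a_0$ and $-\ka$ along $b_0$.
\end{enumerate}
These conditions constrain the branch values and leave one free
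parameter. Let $\varpi$ be the holomorphic differential with period
$2\pi\ii$ on $a_0$ and $0$ on the other $a$-cycles, and put
$$q=\exp\oint_{b_0}\varpi,\qquad a=\frac1{2\pi\ii}\oint_{a_0}\omega^+.$$
For small $u$ and $q$, we construct in Section \ref{sew} the solution
$\Sigma^+_i(u,q)$ whose branch values tend to the $e_j$ as $u\to0$.

Let $\tau$ be the Bergman tau function \cite{KK} of $(\Sigma^+,x)$. The
definition is recalled in Section \ref{tausec}. Define
\begin{equation}\label{Zi}
Z_i(u,q)=\text{const}\cdot
\frac{u\,q\,\partial a/\partial q}{\tau^{12}\,\prod_r (y^+)'(r)}\,.
\end{equation}
The product is over the $m+2$ zeros of $dx$ on $\Sigma_i^+(u,q)$. The
constant is fixed by the condition
$Z_i=y'(r_i)^2/(u^2\Delta(q))+O(1)$ as $u\to0$.

\begin{thm}\label{two}
For every spectral curve and every primitive class $\beta$,
$$\sum_gu^{2g-2}\int_{[\Mbar_g(S,\beta)]^{\red}}\Omega_{g}
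\ \equiv\ [q^{h-1}]\sum_{i=1}^mZ_i(u,q).$$
More generally, replace $\Omega_g$ by
$\Omega_{g,n}(\xi(p_1),\ldots,\xi(p_n))\prod_a\ev_a^*\gamma_a$, where
the $p_a$ lie outside the discs and each $\gamma_a$ is in $H^2(S)$ or is
the point class $\pt$. Then $Z_i$ is multiplied by
$u^{-2}(\omega^+-\omega)(p_a)$ for each point class, and by
$$\sum\ \prod_{\{a,b\}\ \mathrm{matched}}
\frac{\lan\gamma_a,\gamma_b\ran}{u^2}(\sB^+-\sB)(p_a,p_b)
\prod_{a\ \mathrm{unmatched}}\frac{\lan\gamma_a,\beta\ran}{\ka}
\varpi(p_a).$$
The sum is over partial matchings of the $H^2$ insertions.
\end{thm}

In genus 1, $\tau^{12}$ is $\Delta$ times elementary factors. So the
modular form in \eqref{kkv} is the first case of a formula in which the
auxiliary curve $\Sigma^+$ may have any positive genus.

\subsection{Rational spectral curves}
Let $\Sigma=\PP^1$, and let $dx$ and $dy$ have at most simple poles, at
$k\geq3$ points, with residues $\rho_j\neq0$ and $\sigma_j$. Choose a
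coordinate with $r_i=\infty$ in which the poles $w_j$ satisfy
$\sum\sigma_jw_j=-1$. Let
$$m_{jl}=\rho_j\sigma_l-\rho_l\sigma_j,\qquad
L_{jl}=\log\frac{\Theta(z_j-z_l)}{\ka(w_j-w_l)},\qquad L_{jj}=0.$$
Consider the following equations for $x_0$, $y_0$, and the points $z_j$
up to a common translation:
\begin{equation}\label{bethe}
\sum\rho_jz_j=0,\qquad \sum\sigma_jz_j=-\ka,\qquad
\rho_jy_0-\sigma_jx_0+\sum_lm_{jl}L_{jl}=0.
\end{equation}
Let $H$ be the quadratic form
$\sum_{j<l}m_{jl}J(z_j-z_l)(dz_j-dz_l)^2$ on the space
$\sum\rho_jdz_j=\sum\sigma_jdz_j=0$ modulo translation. Define $H_0$ by
writing $1/(\ka(w_j-w_l))$ in place of $J(z_j-z_l)$.

\begin{thm}\label{three}
The system \eqref{bethe} has a unique solution with
$z_j=\ka w_j+O(u^3)$, and
$$Z_i=\frac{-1}{u^2\Delta(q)\sum_j\rho_jw_j^2}\cdot
\frac{\det H_0}{\det H}\cdot
\exp\Big(\sum_j\frac{x_0+\sum_l\rho_lL_{jl}}{\rho_j}\Big).$$
\end{thm}

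Formula \eqref{kkv} is a limit of the case $k=3$.

\subsection{Method}
We write down a model $\sG_\beta$ for the descendent potential of $S$
and evaluate it on all graph sums. There are then two steps:
\begin{enumerate}
\item[(i)] When two zeros of $dx$ collide, the sum of the two terms $Z_i$
is a Grothendieck residue and has no pole. Hence the model satisfies
Pixton's relations.
\item[(ii)] Pixton's relations and a degeneration of $S$ leave one
unknown number in each genus and curve class. The number is fixed by
\eqref{kkv} in the next genus.
\end{enumerate}

The exponential shape of the model, and the residues of half-integral
powers of the Weierstrass function, come from Oberdieck's conjecture
\cite{Ob} on stationary descendents. Its dependence on $\phi$ is that of
the Whitham hierarchy \cite{Dub,Kr}. The denominator of \eqref{Zi} is
known from the genus 1 free energy of matrix models \cite{EKK}. Step (ii)
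refines the induction of \cite[Section 7]{MPT}, and runs the low genus
calculations of Pixton's appendix to \cite{MPT} in reverse.

We use \eqref{kkv} and do not reprove it. Our results are numerical and
concern primitive classes. The imprimitive case would follow from the
multiple cover formula, which Oberdieck and Pandharipande \cite{OP} have
reduced to a Gromov-Witten/Pairs correspondence in families.

\subsection{Plan of the paper}
Section \ref{pot} expresses the integrals of graph sums through the
descendent potential. The model is defined and evaluated in Section
\ref{mod}. Section \ref{ell} contains two lemmas on elliptic curves, and
the handle is attached in Section \ref{sew}. In Section \ref{eval}, we
treat rational spectral curves and carry out step (i). Step (ii) and the
proofs of the theorems are in Section \ref{uni}.

\section{Potentials}\label{pot}

\subsection{Descendents}
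For $k\geq0$, let $\bph_k=\phi_k+\gamma_k+\eta_k\pt$ be a variable in
$H^*(S,\C)$, with $\gamma_k\in H^2$. The reduced descendent potential is
$$\sF_\beta(\bph)=\sum_gu^{2g-2}
\Big\lan\exp\sum_k\tau_k(\bph_k+\delta_{k1})\Big\ran_{g,\beta}\,.$$
It has the following standard properties. Degrees are complex.
\begin{enumerate}
\item[(P1)] {\em String}: the potential is annihilated by
$\sum_k\bph_{k+1}\cdot\partial/\partial\bph_k$.
\item[(P2)] {\em Dilaton}: the genus $g$ part is homogeneous of degree
$2-2g$ in $\bph$. It is therefore defined near every $\phi_1\neq0$.
\item[(P3)] {\em Dimension}: a genus $g$ bracket of insertions
$\tau_{k_a}(\alpha_a)$ vanishes unless $\sum(k_a+\deg\alpha_a-1)=g$.
\item[(P4)] {\em Monodromy}: the potential is invariant under a finite
index subgroup of the stabilizer of $\beta$ in $O(H^2(S,\Z))$.
\end{enumerate}

In curve class 0, the ordinary Gromov-Witten classes of $S$ are the
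numbers $\int_Sc_2(S)^g\prod\alpha_a$. The partition function is
$$\sZ(\bph)=\exp\Big(u^{-2}\int_SF_0(\bph)+24F_1(\phi)\Big),$$
where $F_g$ is the genus $g$ potential of a point. Let
$I(c)=\sum\phi_kc^k/k!$. By \cite{DW},
\begin{equation}\label{point}
\partial_k\partial_lF_0=\frac{c^{k+l+1}}{k!\,l!\,(k+l+1)},\qquad
e^{24F_1}=-\frac1{I'(c)},
\end{equation}
where $c$ is the root of $I$ which vanishes with $\phi_0$.

\subsection{Graph sums}
Fix a graph sum $\Omega$, and take one copy $\bph_j$ of the variables for
each color. Using the inverse of the Poincar\'e pairing, define
$$\mathbb D=\exp\Big(\frac{u^2}2\sum E_{jk,ln}
\Big\lan\frac{\partial}{\partial\bph_{jk}},
\frac{\partial}{\partial\bph_{ln}}\Big\ran\Big),\qquad
\sZ^\Omega=\mathbb D\prod_j\sZ(\bph_j).$$
For a series $\sG$ satisfying (P1)--(P3), let
$$\sG^\Omega=\frac1{\sZ^\Omega}\sum_i
\mathbb D\Big(\sG(\bph_i)\prod_j\sZ(\bph_j)\Big),$$
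expanded at $\bph=\phi^0$. By Wick's formula, $\sG^\Omega$ is a sum over
connected graphs with $\sG$ at one vertex and the class 0 theory at the
others. Each Taylor coefficient is a finite sum.

\begin{lemma}\label{anc}
Let $\overline{\sF}{}^\Omega_\beta$ be the generating series of the
integrals
\begin{equation}\label{ints}
\int_{[\Mbar_{g,n}(S,\beta)]^{\red}}\Omega_{g,n}(t_1,\ldots,t_n)
\prod_a\ev_a^*\alpha_a,\qquad 2g-2+n>0.
\end{equation}
In the coordinates $\bph'(z)=U(z)^{-1}\bph(z)$,
$$\sF_\beta^\Omega=\overline{\sF}{}^\Omega_\beta+
\widehat\sigma\sZ^\Omega/\sZ^\Omega+\mathrm{const}.$$
Here $\widehat\sigma$ is a linear vector field plus $u^{-2}$ times a
quadratic form, and does not depend on $U$ or $\phi^0$. In particular,
$\sF_\beta^\Omega\equiv\overline{\sF}{}^\Omega_\beta$.
\end{lemma}

\begin{proof}
Deform so that $\beta$ is irreducible. The splitting formulas of
\cite[Section 7.3]{MPT} say that the reduced theory is a first order
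deformation of the class 0 theory. By Wick's formula,
$\overline{\sF}{}^\Omega_\beta$ is the transform of the ancestor
potential $\overline{\sF}_\beta$.

The comparison of descendents and ancestors \cite{Giv,KM} reads, to
first order, $\sF_\beta=\overline{\sF}_\beta+\widehat\sigma\sZ/\sZ$.
Here $\widehat\sigma$ is the quantization of an infinitesimally
symplectic operator $\sigma\in z^{-1}\mathrm{End}(H^*(S))[z^{-1}]$ made
from the genus 0 two-point invariants. The operator $\mathbb D$, followed
by the substitution $\bph=U\bph'$, is the quantization of $U^{-1}$
\cite{Giv}. Since $\sigma\otimes1$ commutes with $1\otimes U$,
conjugation by this quantization changes $\widehat\sigma$ only by a
constant. Finally, $\log\sZ^\Omega$ has no terms of genus $g\geq2$,
because $c_2(S)^2=0$.
\end{proof}

\section{The elliptic model}\label{mod}

\subsection{Definition}\label{moddef}
The function $x$ of \eqref{model} presents $\C/(2\pi\ii\Z+\Z\log Q)$ as a
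double cover of the line. Let $\Psi_l$ be the combination of
$J,J',J'',\ldots$ with the same polar part as $\chi_l$. Then
$C_{kl}=-\Res\chi_kd\Psi_l$, and $C$ is symmetric because
$\Res\Psi_kd\Psi_l=0$. Since $J$ has periods $0$ and $-1$, the function
$\Psi_l$ has periods $0$ and $A_l$.

An anti-invariant differential near $\zeta=\infty$ has coordinates
$(\phi,\mu)$ given by the expansion
\begin{equation}\label{coords}
\sum_k\phi_k\,d\chi_k+\sum_k\mu_k\,(2k+1)!!\,\zeta^{-2k-2}d\zeta\,.
\end{equation}
The coordinates of $dv$ are $(0,A)$. Those of $\sum\phi_ld\Psi_l$ are
$(\phi,C\phi)$. Now let
$$y=\sum_k\phi_{k+1}\Psi_k,\qquad \omega=y\,dx.$$
The equation $f_1=0$ says that $y$ has periods $0$ and $-\ka$. The
equation $f_2=0$ says that $\omega$ has coordinates $(\phi,P\phi)$.
Differentiating under the residue gives
\begin{equation}\label{W}
d\cW=-f_1\,dc+f_2\,ds,\qquad
\cW=\Res_{v=0}\sum_k\phi_k\chi_k\,dv-\ka c\,.
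\end{equation}

Give $c$ weight 2 and $s$ weight 1. Then $A_k$ and $C_{kl}$ are
homogeneous of weights $2k+1$ and $2k+2l+2$. Expansion in the coordinate
$s/v$ shows
$$A_k=-s\frac{c^k}{k!}+O(s^3),\qquad
C_{kl}=\frac{c^{k+l+1}}{k!\,l!\,(k+l+1)}+O(s^2).$$
Hence $f_1=f_2=0$ determines $c$ and $s/\ka$ as power series in $u^2$ and
$\phi_0$. At $u=0$, we have $I(c)=0$ and $s/\ka=1/I'(c)$. We now view
$A$, $C$, and $\mu=P\phi$ as functions of $(\phi,u,Q)$. By \eqref{point}
and the homogeneity of $F_0$, the values of $\mu$ and $C$ at $u=0$ are
the gradient and the Hessian of $F_0$.

Define $\sG_\beta$ by
\begin{gather*}
\sZ\,\sG_\beta=[Q^{h-1}]\ \Pi\,\exp\Big(
\frac{\eta\cdot\mu}{u^2}
+\frac{\sum C_{kl}\lan\gamma_k,\gamma_l\ran}{2u^2}
+\frac{\sum A_k\lan\gamma_k,\beta\ran}{\ka}\Big),\\
\Pi=\frac{-\ka}{\Delta(Q)\,s^3\Hess\cW}\,,
\end{gather*}
where $\Hess$ is the Hessian determinant in $(c,s)$. After division by
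$\sZ$, the exponent is regular at $u=0$. So $u^2\sG_\beta$ is a power
series in $u^2$.

\begin{prop}\label{main}
For every primitive class, $\sF_\beta=\sG_\beta$.
\end{prop}

The proof is in Section \ref{uni}. Until then, we study $\sG_\beta$ on
its own.

\subsection{First properties}
\begin{lemma}\label{props}
The series $\sG_\beta$ satisfies {\rm(P1)--(P4)} and agrees with
$\sF_\beta$ in genus 0.
\end{lemma}

\begin{proof}
The string flow replaces $\sum\bph_k\chi_k(x)$ by
$\sum\bph_k\chi_k(x+\varepsilon)$, up to terms vanishing at
$\zeta=\infty$. By \eqref{W}, it moves $c$ to $c-\varepsilon$ and fixes
$s$, $\Hess\cW$, and $F_1$. The exponent in $\sG_\beta$ pairs
$\sum\eta_k\chi_k$ and $\sum\gamma_k\chi_k$, by residues at
$\zeta=\infty$, with three objects: $\omega-\omega|_{u=0}$, the
corresponding difference of canonical bidifferentials, and $dv$. All
three are regular at $\infty$ and move with the translation. We conclude
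(P1).

Scaling $\bph$ and $u$ by a common factor fixes $c$, $s$, and
$\sG_\beta$, which gives (P2). Assign to $u,\phi_k,\gamma_k,\eta_k$ the
weights $1,2-2k,-2k,-2-2k$. Then $\mu_k$ has weight $2k+4$, the exponent
has weight 0, and $\Pi$ has weight $-2$. This is (P3). Property (P4) is
clear.

In genus 0, (P1) and (P2) reduce the comparison to $\phi_0=0$ and
$\phi_1=-1$. By (P3), only the variable $\gamma_0$ remains. If all other
$\phi_k$ vanish, then $A_0=\ka$, $C_{00}=0$, and $\Pi=1/(u^2\Delta)$.
The claim follows from the divisor equation and the Yau-Zaslow formula
\cite{BL}.
\end{proof}

\subsection{Gaussian integration}\label{gauss}
Fix a graph sum and a color $i$. Form the block diagonal matrix $C$ and
the vectors $A,\mu$ by using the functions above in color $i$, and their
values at $u=0$ in the other colors. Let
$$\widetilde A=(1-CE)^{-1}A,\qquad\widetilde C=(1-CE)^{-1}C,$$
$$\mathcal E=\exp\Big(\frac{\eta\cdot\mu}{u^2}
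+\frac{\lan\gamma,\widetilde C\gamma\ran}{2u^2}
+\frac{\widetilde A\cdot\lan\gamma,\beta\ran}{\ka}\Big).$$
For $\widehat\phi$ near $\phi^0$, evaluate
\begin{equation}\label{Y}
\sY_i=[Q^{h-1}]\
\frac{\Pi(\phi_i)\prod_{j\neq i}e^{24F_1(\phi_j)}\
e^{-(h-1)A^TE\widetilde A}\ \mathcal E}
{\det(1-EC)^{11}\,\det(1-E\,\partial\mu/\partial\phi)}
\end{equation}
at the solution of $\phi=\widehat\phi+E\mu(\phi)$.

\begin{prop}\label{gaussprop}
At $\bph=\widehat\phi+\gamma+\eta\pt$, we have
$\sZ^\Omega\sG_\beta^\Omega=\sum_i\sY_i$.
\end{prop}

\begin{proof}
Filter by giving $u$ order 1 and each $\phi_{j0}$ order 2. By the weights
in Lemma \ref{props}, $\mu_k$ has order at least $2k+4$, while $C_{kl}$
and $\partial\mu_k/\partial\phi_l$ have order at least $2k+2l+2$. All the
sums below therefore converge.

The factor of $\mathbb D$ acting on $\gamma$ is a Gaussian integral in
22 copies of the variables. It contributes $\det(1-EC)^{-11}$, replaces
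$A,C$ by $\widetilde A,\widetilde C$, and adds
$$\frac{u^2}{2\ka^2}\lan\beta,\beta\ran A^TE\widetilde A
=-(h-1)A^TE\widetilde A$$
to the exponent. The other factor is
$\exp(u^2\partial_\phi^TE\partial_\eta)$. It sends a series
$X=f(\phi)e^{\eta\cdot\mu/u^2}$ to
$\sum_{n}\partial_\phi^{n}\big((E\mu)^{n}X\big)/n!$, a sum over
multi-indices. By Lagrange-Good inversion, the value at $\widehat\phi$ is
$X(\phi)/\det(1-E\,\partial\mu/\partial\phi)$.
\end{proof}

Together with Proposition \ref{main}, we will obtain the general form of
Theorem \ref{one}.

\begin{thm}\label{general}
For every graph sum, every primitive class, and $g\geq2$, the integrals
\eqref{ints} are the derivatives at $\bph=\phi^0$, in the directions
$t_a\otimes\alpha_a$, of the coefficient of $u^{2g-2}$ in
$\sum_i\sY_i/\sZ^\Omega$.
\end{thm}

\section{Elliptic curves}\label{ell}

\subsection{The tau function}\label{tausec}
Let $r$ be a simple zero of $dx$ on a compact curve, and write
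$x=e+\zeta^2/2$ near $r$. For a differential $\alpha$, let $\alpha(r)$ be
the value of $\alpha/d\zeta$. Let $\sB_{\mathrm{reg}}(r)$ be the constant
term of $\sB/d\zeta d\zeta'-(\zeta-\zeta')^{-2}$. Rauch's formula, at
fixed $x$, is
$$\partial_e\sB(p,p')=\sB(p,r)\sB(r,p').$$
It shows that the equations
$\partial_e\log\tau=-\sB_{\mathrm{reg}}(r)$ are compatible. They define
$\tau$ up to a constant factor.

Let $\mathcal H$ be a family of curves $\C/(2\pi\ii\Z+\Z\log q)$ with a
possibly multivalued function $x$. Assume that $dx$ is meromorphic with
simple zeros and vanishing $a$ and $b$-periods, and that the critical
values are local coordinates on $\mathcal H$. At a pole $p$ of $dx$ of
order $n_p$, assume given a local coordinate $X_p$ in which $x$ does not
vary over $\mathcal H$. Write $v_r=dv(r)$. The next result is in
\cite{KK} for meromorphic $x$.

\begin{lemma}\label{tau}
Up to a constant factor,
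$$\tau^{12}=\Delta(q)\prod_rv_r^{-1}\prod_p(dX_p/dv)^{-n_p}.$$
Moreover, $d\log q=\sum_rv_r^2\,de_r$.
\end{lemma}

\begin{proof}
Put $r$ at $v=0$ and write
$\zeta=v_r^{-1}v(1+\alpha_1v+\alpha_2v^2+\cdots)$. The derivative
$V=\partial_ev$ at fixed $x$ has constant periods, the first of which is
zero. Its only pole is that of $-dv/dx$ at $r$. So
$V=-v_r^2J+\text{const}$. We find $\partial_e\log q=v_r^2$ and
$\partial_e\log\Delta=-24G_2v_r^2$.

Comparing the linear terms of $V$ and $-dv/dx$ gives
$$\partial_e\log v_r=v_r^2(2G_2+7\alpha_1^2-4\alpha_2).$$
At another zero or pole of $dx$, with its coordinate $X$, we have
$\partial_e\log(dX/dv)=-V'$. By the residue theorem, the logarithmic
derivative of all the remaining factors is
$$\Res_{v=0}V'\,d\log(dx/dv)=v_r^2(2G_2+8\alpha_2-5\alpha_1^2).$$
The total is $-12v_r^2(2G_2+\alpha_1^2-\alpha_2)$. Since
$\sB=-J'(v-v')dvdv'$, this equals $-12\sB_{\mathrm{reg}}(r)$.
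\end{proof}

\subsection{Hessians}
Fix singular parts in the coordinates $X_p$. Over $\mathcal H\times\C$,
let $\omega=y\,dx$ be the differential with these singularities and with
$a$-period $2\pi\ii\,a$, for which $y$ has periods $0$ and $-\ka$. In
general, $y$ has poles at the zeros of $dx$. Define a 1-form and a metric
on $\mathcal H$ by
$$\ff=\sum_r\omega(r)v_r\,de_r,\qquad\fg=\sum_rv_r^2\,de_r^2\,.$$
The poles of $y$ disappear exactly where $\ff=0$.

Choose coordinates $(\log q,x_0,t_1,t_2,\ldots)$ on $\mathcal H$, where
$x_0$ is the mean of $x$ on the $a$-cycle and $\partial/\partial x_0$
adds a constant to $x$. Let $\ff'$ be the restriction of $\ff$ to fixed
$q$, and let $D\ff'$ be its Jacobian matrix. Let $\fg'$ be the block of
$\fg$ in the directions $t_\alpha$.

\begin{lemma}\label{hess}
Along the curve $\ff=0$,
$$\frac{q\,da/dq}{\tau^{12}\prod_ry'(r)}=\mathrm{const}\cdot
\frac{\det\fg'\ \prod_p(dX_p/dv)^{n_p}}{\Delta(q)\,\det D\ff'}\,.$$
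The constant does not depend on $u$ or on the singular parts.
\end{lemma}

\begin{proof}
Where $\ff=0$, the derivative $\partial_{e_r}\omega$ at fixed $x$ and $a$
is a single valued holomorphic differential with zero $a$-period. It
therefore vanishes. Expanding at $r$ gives $d(\omega(r))=y'(r)de_r$. So
$D\ff=\sum y'(r)v_rde_r^2$ and
$$\det D\ff/\det\fg=\prod_r y'(r)/v_r\,.$$
By Lemma \ref{tau}, both $\partial_a\ff$ and
$\fg(\partial/\partial x_0,\cdot)$ equal $d\log q$. The first identity
gives $\det D\ff=-(q\,da/dq)\det D\ff'$, and the second gives
$\det\fg=-\det\fg'$. Now substitute the form of $\tau^{12}$.
\end{proof}

For a variation $\delta x$ at fixed $q$ and $v$,
\begin{equation}\label{resforms}
\ff'(\delta)=\sum_r\Res_r\,y\,\delta x\,dv,\qquad
\fg(\delta,\delta)=\sum_r\Res_r\frac{(\delta x)^2dv^2}{dx}\,.
\end{equation}
We will move these residues to the poles of $dx$. If $y$ is meromorphic
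with periods $0$ and $-\ka$, the sum of all residues of
$y\,\delta x\,dv$ is $\ka\,\delta x_0$.

For the family \eqref{model}, we find $\ff'=-d\cW$ and $\fg'=1$. At the
pole, $X=1/\zeta$ and $n=3$. Hence
\begin{equation}\label{Pi}
\Pi=\text{const}\cdot
\frac{u\,Q\,\partial a/\partial Q}{\tau_0^{12}\prod_ry'(r)}\,,
\end{equation}
where $\tau_0$ is the tau function of \eqref{model} and the derivative is
taken at fixed $\phi$.

\section{Attaching a handle}\label{sew}

Let $\Sigma$ be a spectral curve as in Section \ref{spec}. We allow
$\omega$ to be changed by a small meromorphic differential which is
regular on the discs, and put $\widehat\phi=\phi(\omega)$. The sewing
technique is that of \cite{Yam}.

\begin{prop}\label{sewing}
For small $u$ and $q$, the solution of $\phi=\widehat\phi+E\mu(\phi)$
defines a pair $(\Sigma^+_i,\omega^+)$ satisfying {\rm(i)} and {\rm(ii)}
of Section \ref{spec}. Outside the discs,
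\begin{equation}\label{outside}
\omega^+-\omega=\mu\cdot\xi,\qquad\varpi=\widetilde A\cdot\xi,\qquad
\sB^+-\sB=\xi^T\widetilde C\xi\,.
\end{equation}
With a constant depending only on $\Sigma$, $x$, and $i$,
$$\sY_i=\mathrm{const}\cdot[q^{h-1}]\
\frac{u\,q\,\partial a/\partial q}{\tau^{12}\prod_r(y^+)'(r)}\
\mathcal E\,.$$
\end{prop}

\begin{proof}
\noindent{\bf Step 1:} {\em Convergence.}
Cauchy's estimates give $|E_{jk,ln}|\leq M^{k+n+1}k!\,n!$ and
$|\widehat\phi_{jk}|\leq M^{k+1}k!$ for some $M$. For small $Q$, they also
bound $k!\,l!\,|C_{kl}|$ and $k!\,l!\,|P_{kl}|$ by
$(M(|c|+|s|^2))^{k+l+1}$. So $\phi=(1-EP)^{-1}\widehat\phi$ and the
determinants are holomorphic in the finitely many parameters $c_j,s$ near
0. The implicit function theorem solves the remaining equations for these
parameters. The formal series in \eqref{Y} are thus convergent.

\smallskip
\noindent{\bf Step 2:} {\em Differentials.}
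Glue the curve \eqref{model} into the $i^{th}$ disc along an annulus in
$\zeta$. Move the other branch values by $c_j$. The pairs
$(\phi_j,\mu_j)$ describe anti-invariant differentials on the new pieces.

On the annuli, the form $\omega+\mu\cdot\xi$ has coordinates
\eqref{coords} equal to $(\widehat\phi+E\mu,\mu)=(\phi,\mu)$. Its
invariant part is $g(x)dx$ with $g$ holomorphic on the $x$-disc. The form
therefore extends over the new pieces to $\omega^+$. There, $y^+$ is the
function $y$ of Section \ref{moddef} plus $g(x)$. Conditions (i) and (ii)
follow, and $(y^+)'(r)=y'(r)$.

In the same way, $\widetilde A\cdot\xi$ extends with anti-invariant part
$dv+(E\widetilde A)\cdot d\Psi$, and so equals $\varpi$. Its $b_0$-period
gives
\begin{equation}\label{qQ}
q=Q\exp(A^TE\widetilde A).
\end{equation}
The form $\sB(\cdot,p)+\xi^T\widetilde C\xi(p)$ has coordinates
$(\phi',C\phi')$ with $\phi'=(1-EC)^{-1}\xi(p)$. It extends with
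vanishing $a$-periods, which proves the last part of \eqref{outside}.

\smallskip
\noindent{\bf Step 3:} {\em The tau function.}
Let all $m+2$ branch values vary freely. For a ramification point $r$,
put $\alpha_k=d\Psi_k(r)$. Rauch's formula gives
$\partial_{e_r}C=\alpha\alpha^T$. On the model curve containing $r$, the
canonical bidifferential with one argument at $r$ has coordinates
$(0,\alpha)$. By the matching of Step 2, $\sB^+(\cdot,r)$ is obtained
from it by adding $((1-EC)^{-1}E\alpha)\cdot d\Psi$ and an invariant
form, which vanishes at $r$. So sewing increases
$\sB_{\mathrm{reg}}(r)$ by
$$\alpha^T(1-EC)^{-1}E\alpha=-\partial_{e_r}\log\det(1-EC).$$
On the genus 0 pieces, $\sB_{\mathrm{reg}}(r)=0$ before sewing. Hence
\begin{equation}\label{tausew}
\tau=\text{const}\cdot\tau_0\det(1-EC).
\end{equation}

\smallskip
\noindent{\bf Step 4:} {\em Change of variables.}
On the model curve, vary $\phi$ and $Q$ at fixed $u$ and $x$. The
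variation of $y\,dx$ is single valued. It is regular at the ramification
points, because $y\,dx$ vanishes there. So it equals
$\delta\phi\cdot d\Psi+\delta a\,dv$, and
$\delta\mu=C\delta\phi+A\,\delta a$. Consequently,
$$\det(1-E\,\partial\mu/\partial\phi)=\det(1-EC)\,
\big(1-\partial_\phi a\cdot E\widetilde A\big).$$
Along the solution of the fixed point equation,
$d\phi=E\widetilde A\,da$. Therefore
$$\big(1-\partial_\phi a\cdot E\widetilde A\big)\,da=\partial_Qa\,dQ.$$

Write \eqref{Y} as a residue in $Q$. By \eqref{qQ}, the two factors
depending on $h$ combine to $q^{1-h}$. For $j\neq i$, we have
$e^{24F_1(\phi_j)}=-1/y'(r)$ at the ramification point in the $j^{th}$
disc. Substituting \eqref{Pi}, \eqref{tausew}, and the last two displays
yields the result.
\end{proof}

At $\bph=\phi^0$, we have $\sZ^\Omega=\prod b_j^{-1}$ and
$\Pi=b_i/(u^2\Delta)+O(1)$. Since $b_i=-y'(r_i)$, we obtain
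\begin{equation}\label{YZ}
\sY_i/\sZ^\Omega=[q^{h-1}]\,Z_i
\end{equation}
with the normalization of \eqref{Zi}.

\section{Two evaluations}\label{eval}

\subsection{Proof of Theorem \ref{three}}
Let $w$ be the chosen coordinate, and normalize $x$ and $y$ to vanish at
$r_i$. The curve $\Sigma_i^+$ is elliptic. The residues and periods force
$$x=x_0+\sum\rho_j\log\Theta(v-z_j),\qquad\sum\rho_jz_j=0.$$
By \eqref{outside}, $dv=\ka\,dw+O(u^3)$ outside the discs. So
$z_j=\ka w_j+O(u^3)$ after a translation, and $x_0=O(u^2)$.

Apply Lemma \ref{hess} to the family of such functions $x$, with
$X_j=e^{x/\rho_j}$. At $z_j$,
$$\frac{dX_j}{dv}=\frac{\text{const}}{\ka}
\exp\Big(\frac{x_0+\sum_l\rho_lL_{jl}}{\rho_j}\Big).$$
By \eqref{resforms}, $\fg'=-\sum\rho_jdz_j^2$, which has constant
determinant.

Let $\widetilde y=\sum\sigma_l\log\Theta(v-z_l)$. The singular part of
$\omega$ at $z_j$ prescribes the limit of $\rho_jy-\sigma_jx$. Hence
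$y-\widetilde y$ is meromorphic, with value
$(\sigma_jx_0-\sum_lm_{jl}L_{jl})/\rho_j$ at $z_j$ and with $b$-period
$-\ka-\sum\sigma_jz_j$. We may replace $y$ by $y-\widetilde y$ in
\eqref{resforms}. The residue theorem gives
$$\ff'=\Big(\ka+\sum_j\sigma_jz_j\Big)dx_0+
\sum_j\Big(\sigma_jx_0-\sum_lm_{jl}L_{jl}\Big)dz_j\,.$$
So $\ff'=0$ is the system \eqref{bethe}, with $y_0$ a Lagrange
multiplier, and $\det D\ff'$ is a constant multiple of $\det H$. We find
$$Z_i=\frac{\text{const}}{u^2\Delta\cdot\ka^{k-3}\det H}
\exp\Big(\sum_j\frac{x_0+\sum_l\rho_lL_{jl}}{\rho_j}\Big).$$
As $u\to0$, the series $\ka^{k-3}\det H$ tends to $\ka^{k-3}\det H_0$.
The limit is nonzero because $Z_i$ has a pole of order exactly 2. The
solution of \eqref{bethe} is therefore unique. The constant is determined
by $y'(r_i)^2=-1/\sum\rho_jw_j^2$. \qed

\subsection{The class $\lambda_g$}
\begin{prop}\label{modelkkv}
Let $\Omega$ be the graph sum \eqref{hodgedata} with
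$\epsilon_k=(2k-2)!$, which represents $c(\hodge)$. Then
$\sG_\beta^\Omega(\phi^0)\equiv\sF_\beta^\Omega(\phi^0)$.
\end{prop}

\begin{proof}
Take three poles in Theorem \ref{three}, with $m_{12}=m_{23}=m_{31}=1$.
Then $z_j=\ka w_j$, with $w_2-w_1=\rho_3$ and its cyclic permutations.
Also,
$$\sum\rho_jw_j^2=-\rho_1\rho_2\rho_3,\qquad
x_0=\rho_3L_{12}+\rho_1L_{23}+\rho_2L_{31}.$$
The exponent in Theorem \ref{three} reduces to $-L_{12}-L_{23}-L_{31}$,
so
\begin{equation}\label{triple}
\rho_1\rho_2\rho_3\,Z_1=\frac1{u^2\Delta}\prod_{j=1}^3
\frac{\ka\rho_j}{\Theta(\ka\rho_j)}\,.
\end{equation}

We recall the graph sum of this curve \cite{Ey}. The series
$\sum\phi^0_kz^k$ is the saddle point expansion of
$(2\pi z)^{-1/2}\int e^{-x/z}y\,dx$. The form $\xi_0$ is a multiple of
$d(dy/dx)$. After integration by parts, both $\phi^0(z)/z$ and $U(z)$ are
proportional to $z^{-1/2}\int e^{-x/z}dy$. This Beta integral is a
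multiple of
$z^{-1/2}\,\Gamma(-\rho_1/z)\Gamma(-\rho_2/z)/\Gamma(\rho_3/z)$, up to an
exponential in $1/z$. By Stirling's formula, the graph sum is
$(\rho_1\rho_2\rho_3)^{g-1}$ times that of \eqref{hodgedata} with
$\epsilon_k=(2k-2)!\sum_j\rho_j^{1-2k}$.

Give $\epsilon_k$ weight $2k-1$. By (P3), the genus $g$ value of
$\sG_\beta$ on \eqref{hodgedata} is a homogeneous polynomial of weight
$g$. Let $\rho\to(1,-1,0)$ in \eqref{triple} and use \eqref{YZ}. On the
left, the coefficient of $u^{2g-2}q^{h-1}$ tends to $(-1)^g$ times the
value at $\epsilon_k=(2k-2)!$. The right side tends to
$-1/(\Theta(\ka)^2\Delta)$. The claim now follows from \eqref{kkv} and
Lemma \ref{anc}.
\end{proof}

\subsection{The 3-spin curve}\label{spin}
Let $\Sigma=\PP^1$ with
$$x=w^3/3-\nu w,\qquad y=-w,\qquad\nu\neq0.$$
For $a\in\{0,1\}$, define polynomial differentials by
$\alpha_{0a}=w^adw$ and $\alpha_{k+1,a}=(\int_0^w\alpha_{ka})\,dx$. The
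graph sum of $\Sigma$ is the Givental graph sum of the shifted 3-spin
class \cite{DNOPS,PPZ}. The vector $\phi(\alpha_{ka})$ is the Laplace
transform of $\alpha_{ka}$. It equals $z^kU(z)\mathbf e_a$, where
$\mathbf e_0,\mathbf e_1$ is the flat basis. We call the corresponding
linear coordinates {\em flat}.

\begin{prop}\label{regular}
In flat coordinates, every Taylor coefficient of $\sG_\beta^\Omega$ is
regular at $\nu=0$.
\end{prop}

\begin{proof}
The shifted 3-spin class is polynomial in $\nu$, so the coefficients of
$\sZ^\Omega/\sZ^\Omega(\phi^0)$ are as well. We need only consider
$(\sY_1+\sY_2)/\sZ^\Omega(\phi^0)$. Write $\omega=-w\,dx+\alpha=d\Phi(w)$,
where $\alpha$ is a small combination of finitely many $\alpha_{ka}$.

On $\Sigma_i^+$, the function $x$ is elliptic with one triple pole:
$$x=c_0-c_1\ka^2J'+c_2^3\ka^3J''/6\,.$$
In the coordinate $W=\ka/v$, we have
$x=c_0+c_1W^2+c_2^3W^3/3+O(u^2)$. Solving for $w$ near the pole gives a
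Laurent series $w=c_2W+\cdots$ in $1/W$. Its coefficients are holomorphic
in all the parameters, including at $u=0$ and $\nu=0$.

By \eqref{resforms}, $\ff'=-\ka\,d\widehat\cW$, where
$$\widehat\cW=[W^1]\,\Phi(w)-c_0\,.$$
Also $\det\fg'=-\ka^4/c_2^2$. For $X=1/w$, we have $dX/dv=1/(\ka c_2)$ and
$n=4$. Lemma \ref{hess} and Proposition \ref{sewing} give
\begin{equation}\label{groth}
\frac{\sY_i}{\sZ^\Omega(\phi^0)}=K_i(\nu)\ [q^{h-1}]\
\frac{\mathcal E}{u^2\Delta\,c_2^6\,\Hess\widehat\cW}\,,
\end{equation}
evaluated at a critical point of $\widehat\cW$ in $(c_0,c_1,c_2)$.

At $u=0$ and $\alpha=0$, a direct expansion yields
$$\widehat\cW=-(c_2+1)c_0-\frac{\nu c_1}{c_2}+\frac{c_1^3}{3c_2^5}\,.$$
The critical points have $c_2=-1$ and $c_1^2=\nu$, with Hessian $2c_1$.
By \eqref{outside}, $W$ tends to $r_i-w$, so $\Sigma_i^+$ corresponds to
$c_1=r_i$. Since $y'(r_i)^2=1/(2r_i)$, comparison with \eqref{YZ} shows
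$K_i(\nu)=1$.

At $\nu=0$, the two critical points merge into one isolated critical
point of multiplicity 2. For any holomorphic function $X$, the sum of
$X/\Hess\widehat\cW$ over the two points is thus a Grothendieck residue.
It is an integral over a fixed cycle, and is holomorphic in
$(\nu,u,q,\alpha)$ near the origin.

It remains to treat $\mathcal E$. By \eqref{outside}, the coefficients of
its exponent in flat coordinates are residues at $w=\infty$ of
polynomials in $w$ against $\omega^+-\omega$, $\varpi$, and $\sB^+-\sB$,
divided by powers of $u$. Here $\varpi=dv$ and $\sB^+=-J'(v-v')dvdv'$.
The function $y^+$ is the combination of $1$ and the
$\ka^{n+1}J^{(n)}$ which matches the polynomial part of $d\Phi/dx$ in
$W$. Expanding in $W$, we see that each Taylor coefficient of
$\mathcal E$ in $(\gamma,\eta)$ is a power of $u$ times a function $X$ as
above.
\end{proof}

\section{Uniqueness}\label{uni}

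\subsection{Pixton's relations}
Let $\sD_\beta=\sF_\beta-\sG_\beta$. By Lemma \ref{props}, $\sD_\beta$
satisfies (P1)--(P4) and vanishes in genus 0. By (P3), it has no constant
term in genus 1.

We define a linear function $\ell_{g,n}(\,\cdot\,;\alpha_1,\ldots,
\alpha_n)$ on the strata algebra of $\Mbar_{g,n}$, the formal span of
stable graphs decorated by $\kappa$ and $\psi$ classes \cite{PPZ}. On a
$\psi$ monomial, the value is the corresponding bracket of $\sD_\beta$.
The values on monomials containing $\kappa$ classes are forced by the
rule
\begin{equation}\label{push}
\ell_{g,n}(\pi_*\Gamma;\alpha_1,\ldots,\alpha_n)=
\ell_{g,n+1}(\Gamma;\alpha_1,\ldots,\alpha_n,1).
\end{equation}
For a graph, we put the diagonal class of $S$ on every edge, use $\ell$
at one vertex and the class 0 theory at the others, and sum over the
choice of vertex. By (P1) and (P2), the rule \eqref{push} holds for all
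decorated graphs. By (P3), $\ell_{g,n}$ is supported in degree
$g+n-\sum\deg\alpha_a$. The Taylor coefficients of $\sD_\beta^\Omega$ are
the values of $\ell$ on the graph sum $\Omega$.

Let $\mathcal P$ be the system of Pixton's relations \cite{PPZ}. It is
generated by elements
$$\mathcal R^d_{g,(a_1,\ldots,a_n)},\qquad a_i\in\{0,1\},\qquad
3d>g-1+\sum a_i,$$
under multiplication by $\psi$ classes, forgetful push-forward, and
gluing.

\begin{prop}\label{pixton}
The functions $\ell_{g,n}$ vanish on $\mathcal P$.
\end{prop}

\begin{proof}
Insert $\psi_i^{k_i}\mathbf e_{a_i}$ in the graph sum of Section
\ref{spin}. By \cite{PPZ}, the result is a combination, with nonzero
constant coefficients, of the elements
$$\nu^{(g-1+\sum a_i-3d)/2}\ \mathcal R^d_{g,(a_1,\ldots,a_n)}
\prod\psi_i^{k_i}.$$
The stable Taylor coefficients of $\sF_\beta^\Omega$ are regular at
$\nu=0$ by Lemma \ref{anc}. Those of $\sG_\beta^\Omega$ are regular by
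Proposition \ref{regular}. So $\ell$ kills the terms with a negative
power of $\nu$. Push-forward is covered by \eqref{push}. Gluing is
covered by the definition of $\ell$, since at a class 0 vertex the
relations hold in cohomology.
\end{proof}

We need two properties of the strata algebra modulo $\mathcal P$ and
modulo all graphs with an edge. Let $g\geq1$.
\begin{enumerate}
\item[(V1)] The quotient vanishes in degrees at least $g$.
\item[(V2)] For $n=1$, the quotient has dimension at most 1 in degree
$g-1$.
\end{enumerate}
In the tautological ring, these are theorems of Ionel and Looijenga. They
are derived from the $r$-spin relations in \cite{KLLS}, and the $r$-spin
relations lie in $\mathcal P$ by Janda's theorem \cite{Jan}. For (V1),
see also \cite{CGJZ}. The case $n=0$ of (V1) follows from $n=1$ by
push-forward.

\subsection{The last unknown}
\begin{lemma}\label{socle}
Let $g\geq1$. If $\sD_\beta$ vanishes in genus less than $g$, then
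$\ell_{g,1}=0$.
\end{lemma}

\begin{proof}
We compare $\ell$ with a second system of functions. Let
$\ell^*_{g',n}=0$ for $g'<g$, and otherwise
$$\ell^*_{g',n}(\Gamma;\alpha_1,\ldots,\alpha_n)=
\int_Sc_2(S)^{g'-g}\prod\alpha_a\ \cdot
\int_{\Mbar_{g',n}}\Gamma\,\ch_{2g-1}(\hodge).$$
The class $\ch_{2g-1}(\hodge)$ is additive over the vertices of a graph
and vanishes in genus less than $g$. So $\ell^*$ obeys the same gluing
rule as $\ell$. It is supported in the same degrees and kills
$\mathcal P$.

On $\Mbar_{g,1}$, a graph with an edge has only vertices of genus less
than $g$. By (V1), both $\ell_{g,1}$ and $\ell^*_{g,1}$ vanish on
insertions from $H^0$ and $H^2$. In genus $g$, the class $\ch_{2g-1}$ is
a nonzero multiple of $\lambda_g\lambda_{g-1}$, so
$\ell^*_{g,1}(\psi^{g-1};\pt)\neq0$ by \cite{Fab}. By (V2), there is a
number $d$ for which $\ell'=\ell-d\,\ell^*$ satisfies $\ell'_{g,1}=0$.

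With the diagonal of $S$ inserted, $\ell'_{g,2}$ is supported in degree
$g$. By (V1), it is determined by graphs with an edge, and so vanishes.
Similarly, $\ell'_{g+1,0}$ is determined by graphs with an edge. A genus
$g$ vertex of such a graph has valence 1, or is the only vertex and
carries a loop. Hence $\ell'_{g+1,0}=0$.

Represent $\lambda_{g+1}$ by Mumford's graph sum. Proposition
\ref{modelkkv} says that $\ell_{g+1,0}(\lambda_{g+1})=0$. Therefore
$$d\int_{\Mbar_{g+1}}\lambda_{g+1}\ch_{2g-1}(\hodge)=0.$$
The integral is a nonzero multiple of
$\int\lambda_{g+1}\lambda_g\lambda_{g-1}$, which does not vanish
\cite{FP}. So $d=0$.
\end{proof}

\subsection{Point insertions}
By deformation invariance, we may take $S$ elliptically fibered, with
section $\mathsf s$, fiber $\mathsf f$, and
$\beta=\mathsf s+h\mathsf f$. Let
$$\sF=\sum_{h\geq0}q^{h-1}\sF_{\mathsf s+h\mathsf f},\qquad
\sG=\sum_{h\geq0}q^{h-1}\sG_{\mathsf s+h\mathsf f}\,.$$

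\begin{lemma}\label{mult}
The series $\partial_{\eta_k}\log\sF$ and $\partial_{\eta_k}\log\sG$
depend only on $u$, $q$, $\phi$, and the numbers
$\lan\gamma_l,\mathsf f\ran$. Both are $O(u^2)$.
\end{lemma}

\begin{proof}
Degenerate $S$ to the normal cone of a nonsingular fiber, as in
\cite[Section 7.4]{MPT}. Curves meet the fiber once, and on the $K3$ side
they do so at a fixed point. The degeneration formula \cite{LL,MPT}
therefore expresses $\sF$ as a single product of two relative potentials.

We may divide the point insertions as $\eta=\eta'+\eta''$ in any way. The
$K3$ factor does not involve $\eta''$. The factor of the ruled surface
depends only on $\phi$, $\lan\gamma,\mathsf f\ran$, and $\eta''$. The
claim for $\sF$ follows by differentiating at $\eta''=0$.

By definition, $\sG_{\mathsf s+h\mathsf f}$ has the form
$[Q^{h-1}]\,Xe^{(h-1)Y}$. Here
$Y=\ka^{-1}\sum A_l\lan\gamma_l,\mathsf f\ran$, and $X$ does not depend
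on $h$. Lagrange inversion gives $\sG=X/(1-Q\partial_QY)$ at
$Q=qe^{Y(Q)}$. So $\partial_{\eta_k}\log\sG$ is
$u^{-2}(\mu_k-\mu_k|_{u=0})$ at this value of $Q$, which proves the claim
for $\sG$.

Finally, the common genus 0 potential does not involve $\eta$.
\end{proof}

\subsection{Proof of Proposition \ref{main}}
Suppose $\sD=\sF-\sG$ vanishes in genus less than $g$, where $g\geq1$.
Let $\sD_g$ be its coefficient of $u^{2g-2}$, and let $\sF_0$ be the
genus 0 potential. By Lemma \ref{mult},
$$\partial_{\eta_k}\sD_g=\sM_k\,\sF_0\,,$$
where $\sM_k$ is the coefficient of $u^{2g}$ in
$\partial_{\eta_k}\log(\sF/\sG)$. It depends only on $q$, $\phi$, and
$\lan\gamma,\mathsf f\ran$.

Suppose $\sM_k\neq0$. Expand at the point with no insertions, where
$\sF_0=1/\Delta$. The part of $\partial_{\eta_k}\sD_g$ of lowest degree
involves only $\phi$ and $\lan\gamma,\mathsf f\ran$. For each $h$, the
group in (P4) moves the line spanned by $\mathsf f$. So this part
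involves only $\phi$. Some $\sD_\beta$ then has a nonzero genus $g$
bracket of the form $\lan\tau_k(\pt)\prod\tau_{k_a}(1)\ran$. By
\eqref{push}, the bracket is a value of $\ell_{g,1}$, contradicting Lemma
\ref{socle}.

Hence $\ell_{g,n}$ vanishes on all monomials in $\kappa$ and $\psi$ when
a point class is inserted. With no point class, $\ell_{g,n}$ is supported
in degree at least $g$, and (V1) reduces it to graphs with an edge. The
vertices of these graphs have smaller genus, or genus $g$ and fewer than
$n$ half-edges. By induction on $n$, we conclude $\sD_g=0$. \qed

\subsection{Proof of Theorems \ref{one}, \ref{two}, and \ref{general}}
Theorem \ref{general} follows from Lemma \ref{anc} and Propositions
\ref{main} and \ref{gaussprop}.

Theorem \ref{two} follows from Theorem \ref{general}, Proposition
\ref{sewing}, and \eqref{YZ}. For the insertions, note that $\sZ^\Omega$
does not depend on $\gamma$ or $\eta$ when $\widehat\phi=\phi^0$. So only
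$\mathcal E$ is differentiated, and \eqref{outside} gives the stated
factors.

For Theorem \ref{one}, take $m=1$ and the data \eqref{hodgedata}. Then
$\sZ^\Omega(\phi^0)=1$. Consider the system
$$f_1=0,\qquad f_2=0,\qquad \phi-\phi^0-EP\phi=0$$
in the independent variables $c,s,\phi$. Computing its Jacobian
determinant by eliminating $(c,s)$ first, and then by eliminating $\phi$
first, we obtain
$$-\Hess\cW\cdot\det(1-E\,\partial\mu/\partial\phi)
=\mathsf{Jac}\cdot\det(1-EP).$$
Substitution in \eqref{Y} completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{BS} A. Brini and Y. Schuler, {\em Refined Gromov-Witten
invariants}, arXiv:2410.00118.

\bibitem{BL} J. Bryan and N. C. Leung, {\em The enumerative geometry of
$K3$ surfaces and modular forms}, J. AMS {\bf 13}, 371--410, 2000.

\bibitem{CGJZ} E. Clader, S. Grushevsky, F. Janda, and D. Zakharov,
{\em Powers of the theta divisor and relations in the tautological
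ring}, Int. Math. Res. Not., 2018.

\bibitem{DW} R. Dijkgraaf and E. Witten, {\em Mean field theory,
topological field theory, and multi-matrix models}, Nucl. Phys.
{\bf B342}, 1990.

\bibitem{Dub} B. Dubrovin, {\em Geometry of 2D topological field
theories}, Lecture Notes in Math. {\bf 1620}, Springer, 1996.

\bibitem{DNOPS} P. Dunin-Barkowski, P. Norbury, N. Orantin,
A. Popolitov, and S. Shadrin, {\em Dubrovin's superpotential as a global
spectral curve}, J. Inst. Math. Jussieu {\bf 18}, 2019.

\bibitem{DOSS} P. Dunin-Barkowski, N. Orantin, S. Shadrin, and L. Spitz,
{\em Identification of the Givental formula with the spectral curve
topological recursion procedure}, Comm. Math. Phys. {\bf 328}, 2014.

\bibitem{Ey} B. Eynard, {\em Invariants of spectral curves and
intersection theory of moduli spaces of complex curves}, Commun. Number
Theory Phys. {\bf 8}, 2014.

\bibitem{EKK} B. Eynard, A. Kokotov, and D. Korotkin, {\em Genus one
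contribution to free energy in Hermitian two-matrix model}, Nucl. Phys.
{\bf B694}, 2004.

\bibitem{Fab} C. Faber, {\em A conjectural description of the
tautological ring of the moduli space of curves}, Moduli of curves and
abelian varieties, Vieweg, 1999.

\bibitem{FP} C. Faber and R. Pandharipande, {\em Hodge integrals and
Gromov-Witten theory}, Invent. Math. {\bf 139}, 173--199, 2000.

\bibitem{FLZ} B. Fang, C.-C. M. Liu, and Z. Zong, {\em On the remodeling
conjecture for toric Calabi-Yau 3-orbifolds}, J. AMS {\bf 33}, 2020.

\bibitem{Giv} A. Givental, {\em Gromov-Witten invariants and
quantization of quadratic Hamiltonians}, Mosc. Math. J. {\bf 1}, 2001.

\bibitem{Jan} F. Janda, {\em Frobenius manifolds near the discriminant
and relations in the tautological ring}, Lett. Math. Phys. {\bf 108},
2018.

\bibitem{KKV} S. Katz, A. Klemm, and C. Vafa, {\em M-theory, topological
strings, and spinning black holes}, Adv. Theor. Math. Phys. {\bf 3},
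1445--1537, 1999.

\bibitem{KK} A. Kokotov and D. Korotkin, {\em Tau-functions on Hurwitz
spaces}, Math. Phys. Anal. Geom. {\bf 7}, 2004.

\bibitem{KM} M. Kontsevich and Yu. Manin, {\em Relations between the
correlators of the topological sigma-model coupled to gravity}, Comm.
Math. Phys. {\bf 196}, 1998.

\bibitem{KLLS} R. Kramer, F. Labib, D. Lewa\'nski, and S. Shadrin,
{\em The tautological ring of $\mathcal M_{g,n}$ via
Pandharipande-Pixton-Zvonkine $r$-spin relations}, Algebr. Geom.
{\bf 5}, 2018.

\bibitem{Kr} I. Krichever, {\em The $\tau$-function of the universal
Whitham hierarchy, matrix models and topological field theories}, Comm.
Pure Appl. Math. {\bf 47}, 1994.

\bibitem{LL} J. Lee and N. C. Leung, {\em Yau-Zaslow formula on $K3$
surfaces for non-primitive classes}, Geom. Topol. {\bf 9}, 1977--2012,
2005.

\bibitem{MPT} D. Maulik, R. Pandharipande, and R. P. Thomas, {\em Curves
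on $K3$ surfaces and modular forms}, with an appendix by A. Pixton,
J. Topol. {\bf 3}, 2010. arXiv:1001.2719.

\bibitem{Mum} D. Mumford, {\em Towards an enumerative geometry of the
moduli space of curves}, Arithmetic and geometry II, Birkh\"auser, 1983.

\bibitem{Ob} G. Oberdieck, {\em On the descendent Gromov-Witten theory
of a $K3$ surface}, arXiv:2308.09074.

\bibitem{OP} G. Oberdieck and R. Pandharipande, {\em The multiple cover
formula for $K3$ and abelian surfaces}, arXiv:2605.30008.

\bibitem{PPZ} R. Pandharipande, A. Pixton, and D. Zvonkine,
{\em Relations on $\Mbar_{g,n}$ via 3-spin structures}, J. AMS {\bf 28},
2015.

\bibitem{PT} R. Pandharipande and R. P. Thomas, {\em The Katz-Klemm-Vafa
conjecture for $K3$ surfaces}, Forum Math. Pi {\bf 4}, 2016.
arXiv:1404.6698.

\bibitem{Tel} C. Teleman, {\em The structure of 2D semi-simple field
theories}, Invent. Math. {\bf 188}, 2012.

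\bibitem{Yam} A. Yamada, {\em Precise variational formulas for abelian
differentials}, Kodai Math. J. {\bf 3}, 1980.

\end{thebibliography}
\end{document}
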